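\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\Sx}{\mathcal{S}}
\newcommand{\w}{\mathsf{w}}
\newcommand{\Cor}{\mathsf{C}}
\newcommand{\Wick}{\mathsf{G}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\norm}[1]{\left\|#1\right\|}
\newcommand{\br}[1]{\langle #1\rangle}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\renewcommand{\tilde}{\widetilde}

\begin{document}

\title[Derivation of the bosonic Boltzmann-Nordheim equation]{On the derivation of the homogeneous Boltzmann-Nordheim equation for bosons from a many-body Hamiltonian}
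\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We derive the Boltzmann-Nordheim equation from the Schr\"odinger equation for one species of bosons in dimension $d\geq3$. The two-body interaction is time independent and conserves momentum. Its matrix elements have prescribed moduli and generic signs. In the thermodynamic limit followed by the weak coupling limit $\lambda\to0$, the momentum distribution converges with error $O(\lambda^2)$, and the occupation numbers remain independent and geometrically distributed. This holds on every kinetic time interval on which the solution is bounded, with no isotropy or smallness assumption. Removing an ultraviolet cut-off gives the hard spheres equation up to its blow-up time. Local pair potentials, whose signs are not generic, are not covered.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{sec:intro}

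According to Nordheim \cite{No} and to Uehling and Uhlenbeck \cite{UU}, the momentum distribution $f(\tau,v)$ of a homogeneous, weakly interacting Bose gas solves
\begin{equation}\label{BN}
\partial_\tau f=Q_W(f)=\iint_{\R^{2d}}W\,\delta(\xi\cdot\eta)\left[f'f'_*(1+f+f_*)-ff_*(1+f'+f'_*)\right]d\xi\,d\eta .
\end{equation}
We use Carleman's variables
$$v'=v+\xi,\qquad v'_*=v+\eta,\qquad v_*=v+\xi+\eta,$$
with the usual abbreviations $f'=f(v')$ and so on, and we assume $d\geq3$. The function $W=W(v,v_*,v',v'_*)$ corresponds to the collision kernel $B=2^{1-d}|v-v_*|^{d-2}W$. Hard spheres in dimension three are given by $W=1$.

\subsection{The problem and its motivations}

Briant and Einav \cite{BE} established the local Cauchy theory of \eqref{BN} for hard potentials without isotropy. They also pointed out that the equation lacks a counterpart of Lanford's theorem \cite{La}, that is, a derivation from the reversible dynamics of the particles. We prove such a theorem for generic two-body interactions with a given collision kernel.

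Call $W$ \emph{admissible} if $0\leq W\in C_c^\infty((\R^d)^4)$ and $W(k_1,k_2,k_3,k_4)$ is invariant under $k_1\leftrightarrow k_2$ and under $(k_1,k_2)\leftrightarrow(k_3,k_4)$. The gas lives on a torus, so that the momenta are $k\in L^{-1}\Z^d$. Let $a_k,a_k^*$ be the bosonic annihilation and creation operators and $n_k=a_k^*a_k$. A \emph{quartet} is a set $e=\{\{k_1,k_2\},\{k_3,k_4\}\}$, where the four momenta are distinct and $k_1+k_2=k_3+k_4$. We write $k\in e$ if $k$ is one of them. The Hamiltonian is $H=H_0+V$, with
\begin{equation}\label{H}
\begin{gathered}
H_0=\sum_k\omega_kn_k,\qquad \omega_k=\frac{|k|^2}2,\qquad V=\sum_eJ_e\sigma_eh_e,\\
h_e=a^*_{k_1}a^*_{k_2}a_{k_3}a_{k_4}+a^*_{k_3}a^*_{k_4}a_{k_1}a_{k_2},\qquad
\sigma_e=\frac{\lambda}{L^d}\sqrt{\frac{W(k_1,k_2,k_3,k_4)}{\pi}} .
\end{gathered}
\end{equation}
The signs $J_e\in\{-1,1\}$ are chosen once and do not depend on time. For every choice, $H$ conserves the number of particles and the momentum. It is also real in the occupation number basis, so complex conjugation reverses the dynamics.

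Up to terms with repeated momenta and to the cut-off at large momenta, a pair potential $\phi$ gives an interaction of this form. In that case $J_e\sigma_e$ is proportional to $\hat\phi(k_1-k_3)+\hat\phi(k_1-k_4)$. We keep the moduli $\sigma_e$ and prove a result that holds for most choices of the signs.

\subsection{\textit{A priori} expectations for the kinetic limit}

This subsection is heuristic. By Fermi's golden rule, the quartet $e$ makes transitions at a rate proportional to $2\pi\sigma_e^2\delta(\omega_{k_1}+\omega_{k_2}-\omega_{k_3}-\omega_{k_4})$, in which the sign does not appear. If the occupation numbers stay independent, summing these rates gives \eqref{BN} on the time scale $t=\tau/\lambda^2$.

Three things have to be justified. Independence must persist although no randomness is added after time zero. The memory of the unitary evolution must fade. Finally, the bosons must not accumulate in a few modes, which would make the rates large. The conservation laws do not prevent this accumulation: Escobedo and Vel\'azquez \cite{EV} proved that, for hard spheres, bounded and rapidly decaying isotropic data below the critical temperature blow up in finite time.

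\subsection{Previous studies}

The weak coupling limit of quantum gases was studied at the level of perturbation series by Hugenholtz \cite{Hu}, by Benedetto, Castella, Esposito and Pulvirenti \cite{BCEP}, and by Lukkarinen and Spohn \cite{LS}. Erd\H{o}s, Salmhofer and Yau \cite{ESY} obtained the kinetic equation under the hypothesis that the state remains approximately quasi-free. Their work is the closest to ours, and Theorem \ref{theo:thermo} proves a factorisation property of that kind for \eqref{H}. Chen and Hott \cite{CH} found Boltzmann terms as corrections to the dynamics near a condensate. Chen and Holmer \cite{ChHo} obtained a quadratic Boltzmann equation under regularity assumptions on the many-body solution. For fermions, a derivation from a stochastic particle system is given in \cite{CPP}. We do not know of an unconditional derivation of \eqref{BN}, on kinetic times, from a time independent Hamiltonian.

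More is known for classical systems. Deng and Hani derived the wave kinetic equation \cite{DH1,DH2}, and Deng, Hani and Ma extended Lanford's theorem to long times \cite{DHM}. A wave equation with a random matrix was treated in \cite{DGH}, for times shorter than the kinetic one.

The idea of randomising the phases of the couplings is due to Kraichnan \cite{Kr1,Kr2}. He observed that it closes the perturbation series, order by order, in the limit of many modes. The Sachdev-Ye-Kitaev model rests on the same mechanism \cite{SY,MS}. Here the closed equations are those of Kadanoff and Baym \cite{KB} in the second Born approximation, whose formal relation to \eqref{BN} is classical.

\subsection{Goals and strategy}

We first let $L\to\infty$ with $\lambda$ fixed and derive the Kadanoff-Baym equations. Since $\lambda t$ is large, we do not sum a perturbation series. We integrate by parts in the signs, as is done with Gaussian couplings in spin glass dynamics \cite{BDG}. This gives a hierarchy for correlation functions ordered along the Keldysh contour \cite{Ke}. Given exponential bounds on these functions, an iteration in the manner of Lanford proves uniqueness for the limiting hierarchy.

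The main difficulty is to obtain those bounds, because the $a_k$ are unbounded. We regard the signs as additional quantum variables and expand in Walsh functions. The Walsh index then records the quartets that have acted, and the interaction of a mode grows at most linearly in the sum of its occupation number and its number of recorded quartets. Weighted estimates of Combes-Thomas type \cite{CT} show that $L^{-d}\sum n_k^2$ cannot grow quickly, outside an event of superpolynomially small probability. The estimate holds for a short time. At the end of each short interval we use the convergence already obtained to restart it.

The second limit, $\lambda\to0$, is a nonlinear version of Davies' Markov limit \cite{Da}. It follows from a dispersive estimate that loses no derivatives.

\subsection{Organisation of the article}

The results are stated in Section \ref{sec:main}. Section \ref{sec:apriori} contains the \textit{a priori} estimate, Section \ref{sec:thermo} the thermodynamic limit and Section \ref{sec:weak} the weak coupling limit. Hard spheres are treated in Section \ref{sec:hard}.

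\section{Main results}\label{sec:main}

Let $\mathcal G(m)$ be the geometric law on $\{0,1,\dots\}$ with mean $m$. Throughout, $f_0\geq0$ is a Schwartz function. The initial state $\rho$ is diagonal in the occupation number basis, and the $n_k$ are independent with laws $\mathcal G(f_0(k))$. This is the quasi-free state with momentum distribution $f_0$. Set
$$\rho_t=e^{-itH}\rho\,e^{itH},\qquad \br{n_k}_t=\operatorname{Tr}(\rho_tn_k).$$
Let $\mathcal P_t^{k_1,\dots,k_\ell}$ be the joint law of $n_{k_1},\dots,n_{k_\ell}$ in the state $\rho_t$. These objects depend on $J=(J_e)$, and $\E$ denotes the uniform average over $J$.

\begin{theorem}\label{theo:main}
Let $d\geq3$ and let $W$ be admissible. Let $f\geq0$ be a bounded continuous solution of \eqref{BN} on $[0,T]\times\R^d$ with initial datum $f_0$. There exist $C,\lambda_0>0$ such that, for $0<\lambda\leq\lambda_0$,
\begin{equation}\label{main1}
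\limsup_{L\to\infty}\ \sup_{0\leq\tau\leq T}\ \E\,\frac1{L^d}\sum_k\left|\br{n_k}_{\tau/\lambda^2}-f(\tau,k)\right|\leq C\lambda^2 .
\end{equation}
Moreover, for every $\ell\geq1$,
\begin{equation}\label{main2}
\limsup_{L\to\infty}\ \sup_{0\leq\tau\leq T}\ \sup_{\substack{k_1,\dots,k_\ell\\ \text{distinct}}}\E\,d_{TV}\Big(\mathcal P^{k_1,\dots,k_\ell}_{\tau/\lambda^2},\ \bigotimes_{i=1}^\ell\mathcal G(f(\tau,k_i))\Big)\leq C\ell\lambda^2 .
\end{equation}
\end{theorem}

For hard spheres we use the following case of \cite[Theorems 2.1 and 2.2]{BE}. If $d=3$ and $W=1$, there is a unique non-negative solution $f\in L^\infty_{loc}([0,T_0),L^1_2\cap L^\infty)$ with datum $f_0$ that preserves mass and energy. For all $s\geq0$ and $T<T_0$, the function $(1+|v|^s)f$ is bounded on $[0,T]\times\R^3$. Either $T_0=\infty$ or $\norm{f(\tau)}_{L^\infty}$ is unbounded as $\tau\to T_0$.

Fix a smooth non-increasing function $\chi$, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$, and set
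$$W_R(k_1,k_2,k_3,k_4)=\chi\Big(\frac1{2R^2}\sum_{i=1}^4|k_i|^2\Big).$$

\begin{theorem}\label{theo:hard}
Let $d=3$, let $f$ be the hard spheres solution with datum $f_0$, and let $T<T_0$. For the Hamiltonian \eqref{H} with $W=W_R$,
$$\lim_{R\to\infty}\ \limsup_{\lambda\to0}\ \limsup_{L\to\infty}\ \sup_{0\leq\tau\leq T}\ \E\,\frac1{L^3}\sum_k\left|\br{n_k}_{\tau/\lambda^2}-f(\tau,k)\right|=0 .$$
The left-hand side of \eqref{main2} also tends to zero as $\lambda\to0$ and then $R\to\infty$.
\end{theorem}

\begin{remark}
\begin{enumerate}
\item The average over $J$ is taken outside the absolute value. By Markov's inequality, at each kinetic time the conclusion holds for individual Hamiltonians, with the exception of a vanishing fraction of them.
\item The time $T$ is limited only by the lifespan of the solution. If $f_0$ is isotropic and below the critical temperature, then $T_0<\infty$ by \cite{EV}. Theorem \ref{theo:hard} then shows that the limiting occupation numbers of the quantum gas exceed every bound before the kinetic time $T_0$. We make no claim after that time.
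\item The genericity of the signs is essential to the proof. The derivation for a fixed local potential, for instance $J_e\equiv1$, is not settled here. The order of the limits is also used: we obtain no polynomial relation between $L$ and $\lambda$.
\end{enumerate}
\end{remark}

In Sections \ref{sec:apriori} to \ref{sec:weak}, $W$ is admissible. We fix an open ball $B_0$ with $\operatorname{supp}W\subset B_0^4$ and write
$$N=L^d,\qquad \Lambda=B_0\cap L^{-1}\Z^d,\qquad \br x=(1+|x|^2)^{1/2}.$$
For large $L$, $|\Lambda|$ is comparable to $N$. The modes outside $\Lambda$ are decoupled and their state is stationary. Also $f=f_0$ outside $B_0$. We therefore keep only the modes in $\Lambda$ and the quartets formed from them. A given momentum belongs to at most $CN^2$ quartets, and two distinct momenta belong together to at most $CN$.

\section{A priori estimate: control of the occupation numbers}\label{sec:apriori}

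In this section $\lambda$ and a final time $t_*$ are fixed, and constants may depend on them. The only property of the coefficients that we use is
\begin{equation}\label{sigma}
0\leq\sigma_e\leq C/N.
\end{equation}
All bounds are uniform over coefficients satisfying \eqref{sigma}.

\subsection{The monitored evolution}

To control the fluctuations in $J$, we work with two copies of the gas. They have the same signs, do not interact with each other, and start in the state $\rho\otimes\rho$. In Sections \ref{sec:apriori} and \ref{sec:thermo}, $H_0$, $h_e$, $V$ and $H$ denote the sums of the corresponding operators of the two copies. The symbol $a_k$ denotes an annihilation operator of either copy, and $\nu_k$ is the total number of particles of momentum $k$ in both. Set
$$Y=\frac1N\sum_{k\in\Lambda}(1+\nu_k)^2 .$$

Let $\mathcal F$ be the Fock space of the two copies. We represent $\rho\otimes\rho$ by a unit vector $\Psi\in\mathcal F\otimes\mathcal K$, where $\mathcal K$ is an auxiliary space on which no operator acts. We start the evolution from
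$$\Psi_0=\one\Big(\sum_k\nu_k\leq N^2\Big)\Psi .$$
Since $\sum\nu_k$ has mean $O(N)$, we have $\norm{\Psi-\Psi_0}\to0$. Vectors that depend on $J$ belong to the Hilbert space $\mathcal H=L^2(J;\mathcal F\otimes\mathcal K)$. \emph{Norms and scalar products include the average $\E$}, unless stated otherwise.

A \emph{letter} is one of the operators $a_k(s)=e^{is\omega_k}a_k$ or $a_k^*(s)=e^{-is\omega_k}a_k^*$, labelled by its time $s\in[0,t_*]$. A \emph{history} is a finite list of letters with non-decreasing times. Its \emph{multiplicity} is the largest number of letters that have the same momentum.

Let $K_0\geq1$ and $\delta>0$, and set $t_j=j\delta$ and $P=\one(Y\leq2K_0)$. The \emph{monitored vector} $\Phi(t)$ of a history is obtained from $\Psi_0$ as follows. We run the evolution $e^{-isH}$ up to time $t$. Each letter with time $s\leq t$ is applied at time $s$, in the order of the list. The projection $P$ is applied at every time $t_j<t$, after the letters of that time. The projections are a device of the proof and will be removed in Section \ref{sec:thermo}.

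\begin{prop}\label{prop:apriori}
For every $K_0\geq1$ there exist $\delta>0$, with $t_*/\delta$ an integer, and constants $C_\mu$ with the following property. Let $p,\mu\geq1$ and $L\geq L_0(p)$. For every history with at most $p$ letters and multiplicity at most $\mu$,
$$\sup_{t\leq t_*}\norm{\Phi(t)}\leq C_\mu^p .$$
\end{prop}

\subsection{A weighted estimate}

The Walsh functions $\prod_{e\in S}J_e$, where $S$ is a set of quartets, form an orthonormal basis of $L^2(J)$. Multiplication by $J_e$ adds $e$ to $S$ if it is absent and removes it otherwise. We view a vector of $\mathcal H$ as a $\mathcal K$-valued function of $x=(S,\mathbf n)$, where $\mathbf n$ lists the occupation numbers of both copies. For $0<\varepsilon\leq1$ define
$$m_k=\#\{e\in S:\ k\in e\},\qquad z_k=1+\nu_k+\varepsilon m_k,\qquad Z_\varepsilon=\frac1N\sum_{k\in\Lambda}z_k^2 .$$
Set $K=64K_0$, $\Pi=\one(Y\leq K)$ and $H_K=H_0+\Pi V\Pi$.

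\begin{lemma}\label{lem:weights}
Let $\psi\in\mathcal H$ have a bounded number of particles, let $t\geq0$ and let $L$ be large.
\begin{enumerate}
\item[(i)] If $\varepsilon=1$ and $w_\beta=\prod_kz_k^{\beta_k}$ with $0\leq\beta_k\leq\mu$, then
$$\norm{w_\beta e^{-itH_K}\psi}\leq e^{C_\mu t\sum_k\beta_k}\norm{w_\beta\psi}.$$
\item[(ii)] If $1\leq q\leq\sqrt N$, then
$$\norm{Z_\varepsilon^qe^{-itH_K}\psi}\leq e^{Cqt/\sqrt\varepsilon}\norm{Z_\varepsilon^q\psi}.$$
\end{enumerate}
The constants depend on $K$, but not on $L$, $q$ or $\varepsilon$.
\end{lemma}

\begin{proof}
Call $(x,x')$ a \emph{move} with label $e$ if $e\notin S$, $S'=S\cup\{e\}$, and $\mathbf n'$ is obtained from $\mathbf n$ by one of the four monomials of $h_e$. Every non-zero matrix element of $V$ corresponds to a move or to the reverse of a move, and
$$|V_{x'x}|^2\leq\sigma_e^2\prod_{l\in e}(1+\nu_l(x)).$$
Fix $k$. At most $4m_k(x')$ moves end at $x'$ and have a label containing $k$. For the moves that start at $x$ and have a label containing $k$, \eqref{sigma} and the Cauchy-Schwarz inequality give
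\begin{equation}\label{row}
\begin{split}
\sum|V_{x'x}|^2&\leq\frac{C(1+\nu_k)}{N^2}\sum_{k_2}(1+\nu_{k_2})\sum_{k_3+k_4=k+k_2}(1+\nu_{k_3})(1+\nu_{k_4})\\
&\leq C(1+\nu_k)Y^{3/2}.
\end{split}
\end{equation}

In case (i) put $w=w_\beta$, $\alpha_k=\beta_k/z_k$ and $\kappa=\sum\beta_k$. In case (ii) put $w=Z_\varepsilon^q$, $\alpha_k=qz_k/(NZ_\varepsilon)$ and $\kappa=q$. In both cases $\sum_k\alpha_kz_k=\kappa$. We claim that, for a move with label $e$,
\begin{equation}\label{ratio}
\left|\frac{w(x')}{w(x)}-\frac{w(x)}{w(x')}\right|\leq C\sum_{k\in e}\sqrt{\alpha_k(x)\alpha_k(x')},
\end{equation}
where $C$ depends on $\mu$ in case (i). The move changes only the $z_k$ with $k\in e$, each by at most $2$, and $z_k\geq1$. This gives the claim in case (i). In case (ii), the relative change of $Z_\varepsilon$ is at most $C\sum_{k\in e}z_k/(NZ_\varepsilon)$. This quantity is $O(N^{-1/2})$, because $z_k\leq\sqrt{NZ_\varepsilon}$ and $Z_\varepsilon\geq|\Lambda|/N$. The claim follows since $q\leq\sqrt N$.

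Let $\phi=we^{-itH_K}\psi$. The weight commutes with $H_0$ and $\Pi$, so \eqref{ratio} gives
$$\frac d{dt}\norm\phi^2\leq C\sum_{\substack{\text{moves}\\ Y(x)\leq K}}\ \sum_{k\in e}\Big(\sqrt{\alpha_k(x)}\,|V_{x'x}|\,|\phi(x)|\Big)\Big(\sqrt{\alpha_k(x')}\,|\phi(x')|\Big).$$
By the Cauchy-Schwarz inequality, \eqref{row} and the count of the moves that end at $x'$, the right-hand side is at most
$$CK^{3/4}\Big(\sum_{x,k}\alpha_k(1+\nu_k)|\phi(x)|^2\Big)^{1/2}\Big(\sum_{x',k}\alpha_km_k|\phi(x')|^2\Big)^{1/2}\leq\frac{CK^{3/4}\kappa}{\sqrt\varepsilon}\norm\phi^2 .$$
Gr\"onwall's lemma concludes.
\end{proof}

\subsection{Proof of Proposition \ref{prop:apriori}}

Let $\Phi_K$ be defined like $\Phi$, with $H_K$ in place of $H$. All the vectors below have at most $N^2+p$ particles. On such vectors, for large $L$, a letter has norm at most $2N$ and $\norm V\leq CN^6$. In the state $\Psi$ the $\nu_k$ are independent, every $m_k$ vanishes, and
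\begin{equation}\label{initial}
\br{\Psi,(1+\nu_k)^r\Psi}\leq C^rr!\,.
\end{equation}

\emph{Step 1: the bound for $\Phi_K$.} If $A$ is a letter of momentum $k$ and $\beta_k\leq\mu$, then $\norm{w_\beta A\psi}\leq2^\mu\norm{z_k^{1/2}w_\beta\psi}$. The projection $P$ commutes with the weights. We start with $\beta=0$ at time $t$ and go backwards through the history, using Lemma \ref{lem:weights}(i) between the letters. At every stage $\beta_k\leq\mu/2$ and $\sum\beta_k\leq p/2$. With \eqref{initial} we obtain
\begin{equation}\label{cutoffbound}
\norm{\Phi_K(t)}\leq C_\mu^p .
\end{equation}

\emph{Step 2: a rough bound on $Z_1$.} Take $q=\lceil\log^2N\rceil$. We expand $Y^{2q}$ and choose its $2q$ summation indices one after the other. In the bound given by \eqref{initial}, a new index costs a factor $C$ and a repeated index costs a factor $Cq^2$. There are at most $2q$ ways to repeat an index. Hence
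$$\norm{Z_1^q\Psi_0}^2\leq\br{\Psi,Y^{2q}\Psi}\leq(C+Cq^3/N)^{2q}.$$
A letter changes $\sqrt{Z_\varepsilon}$ by at most $N^{-1/2}$. It therefore multiplies $\norm{Z_\varepsilon^q\,\cdot\,}$ by at most $4N$. Lemma \ref{lem:weights}(ii) gives
\begin{equation}\label{rough}
\norm{Z_1^q\Phi_K(t)}\leq(4N)^{p(t)}K_1^q,\qquad t\leq t_*,
\end{equation}
where $p(t)$ is the number of letters applied up to time $t$. The constant $K_1$ does not depend on $\delta$ or on the history.

\emph{Step 3: the cut-off is rarely approached.} Choose $\varepsilon\leq1$ with $\varepsilon^2K_1\leq2K_0$. Then choose $\delta$, dividing $t_*$, such that $e^{C\delta/\sqrt\varepsilon}\leq2$ for the constant of Lemma \ref{lem:weights}(ii). Since $Z_\varepsilon\leq\max(4Y,4\varepsilon^2Z_1)$, \eqref{rough} gives
$$\norm{Z_\varepsilon^qP\Phi_K(t_j)}\leq2(4N)^{p(t_j)}(8K_0)^q .$$
For $t\in(t_j,t_{j+1}]$ it follows that $\norm{Z_\varepsilon^q\Phi_K(t)}\leq2(4N)^p(16K_0)^q$. As $Y\leq Z_\varepsilon$ and $K/2=32K_0$,
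\begin{equation}\label{rare}
\norm{\one(Y\geq K/2)\Phi_K(t)}\leq2(4N)^p2^{-q},\qquad0<t\leq t_* .
\end{equation}
The right-hand side decays faster than every power of $N$.

\emph{Step 4: removal of the cut-off.} A move changes $\sqrt Y$ by at most $2N^{-1/2}$. So $(H-H_K)\one(Y<K/2)=0$ for large $L$. By Duhamel's formula and \eqref{rare},
$$\norm{\Phi(t)-\Phi_K(t)}\leq(2N)^p\int_0^t\norm{(H-H_K)\Phi_K(u)}du\leq Ct_*N^6(4N)^{2p}2^{-q}\longrightarrow0 .$$
Together with \eqref{cutoffbound}, this proves the proposition.\qed

\section{The thermodynamic limit}\label{sec:thermo}

For $x\in\R$ define the trilinear operator
$$\Sx_x(F_1,F_2,F_3)(v)=\frac1{2\pi}\iint W\,e^{ix\,\xi\cdot\eta}\,F_1(v')F_2(v'_*)F_3(v_*)\,d\xi\,d\eta .$$
The unknowns of the Kadanoff-Baym equations are two functions $g_v(t,s)$ and $\tilde g_v(t,s)$ satisfying
\begin{equation}\label{hermitian}
g(s,t)=\overline{g(t,s)},\qquad\tilde g(s,t)=\overline{\tilde g(t,s)} .
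\end{equation}
For $u\leq t$, and with all the arguments evaluated at $(t,u)$, set
$$\Sigma(t,u)=\Sx_{t-u}\big(g,g,\overline{\tilde g}\,\big),\qquad\tilde\Sigma(t,u)=\Sx_{t-u}\big(\tilde g,\tilde g,\overline g\big).$$
For $s\leq t$ set
$$I(t,s)=\int_0^s\big[\Sigma(t,u)\tilde g(u,s)-\tilde\Sigma(t,u)g(u,s)\big]du .$$
The equations are, for $0\leq s\leq t$,
\begin{equation}\label{KB}
\left\{\begin{aligned}
&\partial_tX(t,s)=\lambda^2I(t,s)-\lambda^2\int_s^t(\tilde\Sigma-\Sigma)(t,u)X(u,s)\,du,\qquad X\in\{g,\tilde g\},\\
&\frac d{dt}g(t,t)=2\lambda^2\operatorname{Re}I(t,t),\qquad\tilde g(t,t)=1+g(t,t),\qquad g(0,0)=f_0 .
\end{aligned}\right.
\end{equation}

\begin{theorem}\label{theo:thermo}
Fix $\lambda$ and $t_*$. Suppose that \eqref{hermitian}--\eqref{KB} has a solution that is bounded and uniformly continuous on $[0,t_*]^2\times\R^d$. Then $g(t,t)\geq0$ and, for every $\ell$,
$$\lim_{L\to\infty}\ \sup_{t\leq t_*}\ \sup_{\substack{k_1,\dots,k_\ell\\ \text{distinct}}}\E\,d_{TV}\Big(\mathcal P_t^{k_1,\dots,k_\ell},\ \bigotimes_{i=1}^\ell\mathcal G(g_{k_i}(t,t))\Big)=0 .$$
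\end{theorem}

\subsection{Correlation functions and the Wick rule}

A \emph{word} is a list of letters with a bar,
$$\w=A_1\cdots A_p\,|\,A_{p+1}\cdots A_n ,$$
whose times are non-decreasing before the bar and non-increasing after it. Its multiplicity is defined as for histories. A word determines the two histories $(A_1^*,\dots,A_p^*)$ and $(A_n,\dots,A_{p+1})$, whose monitored vectors we call $\Phi^-$ and $\Phi^+$. If the times of $\w$ are at most $t_j$, set
$$\Cor_j(\w)=\br{\Phi^-(t_j),\Phi^+(t_j)} .$$
The scalar product is linear in its second argument.

The \emph{Wick value} $\Wick(\w)$ is the sum, over all pairings of the letters, of the product of the contractions of the pairs. Each pair is read in its order in $\w$. For two letters of the same copy and the same momentum,
$$a_k^*(s)a_k(t)\mapsto g_k(t,s),\qquad a_k(t)a_k^*(s)\mapsto\tilde g_k(t,s).$$
All other contractions vanish. We extend $\Cor_j$ and $\Wick$ by linearity. Both are conjugated when $\w$ is replaced by the adjoint word $\w^*$.

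The operator $(1+\nu_k)^2$ is a combination of products of at most four letters of time $t$. Let $y_k(t)$ be its Wick value, which is a real polynomial in $g_k(t,t)$. We fix $K_0\geq1$ such that
\begin{equation}\label{K0}
\frac1N\sum_{k\in\Lambda}|y_k(t)|\leq K_0\qquad\text{for }t\leq t_*,\ L\geq1,
\end{equation}
and we take $\delta$ from Proposition \ref{prop:apriori}. For words of length at most $n$ and multiplicity at most $\mu$, and for $L\geq L_0(n)$, we then have
\begin{equation}\label{exp}
|\Cor_j(\w)|+|\Wick(\w)|\leq C_\mu^n .
\end{equation}

\begin{prop}\label{prop:wick}
For all $n$ and all $j\leq t_*/\delta$, we have $\Cor_j(\w)-\Wick(\w)\to0$ as $L\to\infty$, uniformly over the words of length at most $n$ with times at most $t_j$.
\end{prop}

\subsection{The hierarchy}

Let $\w$ have times at most $t_{j+1}$, and let $t\in[t_j,t_{j+1}]$. We denote by $\w^t$ the word in which each time $s$ is replaced by $\min(s,t)$. The letters with $s>t$ are called \emph{moving}. They form a block around the bar.

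Suppose that the $i$-th letter of $\w^t$ is moving and equals $a_k(t)$. For a quartet $e=\{\{k,k_2\},\{k_3,k_4\}\}$ set
$$b_e(t)=a^*_{k_2}(t)a_{k_3}(t)a_{k_4}(t),\qquad\Omega_e=\omega_k+\omega_{k_2}-\omega_{k_3}-\omega_{k_4},$$
where the letters belong to the same copy as $a_k(t)$. In terms of letters of time $u$,
\begin{equation}\label{he}
h_e=e^{-iu\Omega_e}b_e^*(u)a_k(u)+e^{iu\Omega_e}a_k^*(u)b_e(u)+(\text{the same terms for the other copy}).
\end{equation}
Let $\w^\pm_{i,e,u}$ be obtained from $\w^t$ by replacing the $i$-th letter with $b_e(t)$ and inserting \eqref{he} at time $u<t$. The insertion is made after the bar for the sign $+$ and before the bar for the sign $-$. For a linear functional $\mathsf F$ on words, define
\begin{equation}\label{Di}
\D_i\mathsf F(\w^t)=-\sum_{e\ni k}\sigma_e^2e^{it\Omega_e}\int_0^t\big[\mathsf F(\w^+_{i,e,u})-\mathsf F(\w^-_{i,e,u})\big]du .
\end{equation}
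For a moving creation letter, $\D_i\mathsf F(\w^t)$ is the complex conjugate of the expression \eqref{Di} associated with the corresponding annihilation letter of $(\w^t)^*$.

In the next two lemmas, $t\in(t_j,t_{j+1})$ differs from the times of $\w$. The errors are uniform in $t$ and over words of a given length.

\begin{lemma}\label{lem:hierarchy}
We have
$$\frac d{dt}\Cor_{j+1}(\w^t)=\sum_{i\text{ moving}}\D_i\Cor_{j+1}(\w^t)+O(N^{-1}).$$
\end{lemma}

\begin{proof}
The evolution from $t$ to $t_{j+1}$ is unitary. Thus $\Cor_{j+1}(\w^t)=\br{\Phi^-(t),B_t\Phi^+(t)}$, where $B_t$ is the product of the moving letters and $\Phi^\pm$ are built from the other letters. The phases in the letters cancel the contribution of $H_0$, so the derivative is $\br{\Phi^-,i[V,B_t]\Phi^+}$. We expand the commutator by Leibniz' rule. By conjugation it is enough to consider an annihilation letter, for which
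$$i[V,a_k(t)]=-i\sum_{e\ni k}\sigma_ee^{it\Omega_e}J_e\,b_e(t).$$
Its contribution is
\begin{equation}\label{contribution}
-i\sum_{e\ni k}\sigma_ee^{it\Omega_e}\,\E\big[J_eF_e(J_e)\big].
\end{equation}
Here $F_e$ is the scalar product in $\mathcal F\otimes\mathcal K$, at fixed signs, with $a_k(t)$ replaced by $b_e(t)$. We regard it as a smooth function of a real variable standing in place of $J_e$. Since $\E[J_eF_e(0)]=0$ and $J_e^2=1$,
$$\E\big[J_eF_e(J_e)\big]=\int_0^1\E F_e'(yJ_e)\,dy .$$

The initial vector, the letters and $P$ do not depend on $J$. By Duhamel's formula, differentiation in $J_e$ therefore inserts $-i\sigma_eh_e$ in $\Phi^+$ or in $\Phi^-$, at a time that is integrated over $[0,t]$. In particular,
$$\E F_e'(J_e)=-i\sigma_e\int_0^t\big[\Cor_{j+1}(\w^+_{i,e,u})-\Cor_{j+1}(\w^-_{i,e,u})\big]du .$$
The second derivative contains two such insertions. Replacing $J_e$ by $yJ_e$ amounts to replacing $\sigma_e$ by $y\sigma_e$, which preserves \eqref{sigma}. Proposition \ref{prop:apriori} and the Cauchy-Schwarz inequality give $\E|F_e''(yJ_e)|\leq C_n\sigma_e^2$ for $0\leq y\leq1$. Hence \eqref{contribution} equals $\D_i\Cor_{j+1}(\w^t)$ up to an error of at most $C_n\sum_{e\ni k}\sigma_e^3=O(N^{-1})$.
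\end{proof}

Call the quartet $e$ in \eqref{Di} \emph{fresh} if none of $k_2,k_3,k_4$ occurs in $\w$. If $\w$ has length $n$, at most $CnN$ quartets are not fresh. By \eqref{exp}, used with multiplicity $n+6$, they contribute $O(N^{-1})$ to $\D_i\Cor_{j+1}$ and to $\D_i\Wick$. If $e$ is fresh and $\w$ has multiplicity at most $\mu$, with $\mu\geq2$, then $\w^\pm_{i,e,u}$ consists of four words of length $n+6$ and \emph{multiplicity still at most $\mu$}. Indeed, one letter of momentum $k$ is removed and one is inserted, and each new momentum occurs twice.

\begin{lemma}\label{lem:wickhierarchy}
As $L\to\infty$,
$$\frac d{dt}\Wick(\w^t)=\sum_{i\text{ moving}}\D_i\Wick(\w^t)+o(1).$$
\end{lemma}

\begin{proof}
Consider a moving letter $a_k(t)$ and a fresh quartet $e$. The three letters of $b_e(t)$ can only be contracted with inserted letters, so only the first term of \eqref{he} contributes. These three contractions give $\tilde g_{k_3}\tilde g_{k_4}\overline{g_{k_2}}$ for the sign $+$ and $g_{k_3}g_{k_4}\overline{\tilde g_{k_2}}$ for the sign $-$, evaluated at $(t,u)$. The remaining letters form the word $\w^\pm_{i,u}$, which is $\w^t$ with its $i$-th letter moved to time $u$, after or before the bar.

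Write $k_3=k+\xi$ and $k_4=k+\eta$. Then $\Omega_e=\xi\cdot\eta$, and the pairs $(\xi,\eta)$ and $(\eta,\xi)$ give the same quartet. The sum over fresh $e$ is thus a Riemann sum with weight $\lambda^2W/(2\pi N^2)$, from which $O(N)$ terms are missing. By uniform continuity,
\begin{equation}\label{limitD}
\D_i\Wick(\w^t)=-\lambda^2\int_0^t\big[\tilde\Sigma_k(t,u)\Wick(\w^+_{i,u})-\Sigma_k(t,u)\Wick(\w^-_{i,u})\big]du+o(1).
\end{equation}

We expand \eqref{limitD} over pairings. Suppose that the $i$-th letter is paired with $a_k^*(s)$, where $s\leq t$, and that their contraction in $\w^t$ is $X_k(t,s)$ with $X\in\{g,\tilde g\}$. If $u>s$, the order of the two letters is unchanged in both $\w^\pm_{i,u}$, and their contraction is $X_k(u,s)$. If $u<s$, their contraction is $g_k(u,s)$ in $\w^+_{i,u}$ and $\tilde g_k(u,s)$ in $\w^-_{i,u}$. The other contractions do not change. Thus the integral term of \eqref{limitD} replaces the factor $X_k(t,s)$ by the right-hand side of the first line of \eqref{KB}.

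If the partner is not moving, this is the time derivative of the contraction. If the partner is moving, then $s=t$ and the two letters together contribute $\lambda^2I_k(t,t)+\lambda^2\overline{I_k(t,t)}$. This is again the derivative of the contraction, by the second line of \eqref{KB}. Moving creation letters are treated by conjugation. The product rule gives the lemma.
\end{proof}

\subsection{Proof of Proposition \ref{prop:wick}}

We use induction on $j$. The state $\rho\otimes\rho$ is quasi-free, so the Wick rule holds exactly for $\Psi$ and letters of time $0$. The case $j=0$ then follows from $\norm{\Psi-\Psi_0}\to0$ and \eqref{initial}. Assume the statement for $j$.

\emph{Step 1: the projection at time $t_j$ is negligible.} Let $\Phi$ be the monitored vector at time $t_j$ of a history with at most $p$ letters. Set $\bar y=N^{-1}\sum_ky_k(t_j)$ and $X_k=(1+\nu_k)^2-y_k(t_j)$. Then
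$$\norm{(Y-\bar y)\Phi}^2=\frac1{N^2}\sum_{k,l\in\Lambda}\br{\Phi,X_kX_l\Phi} .$$
Each term is the value of $\Cor_j$ on a bounded combination of words of length at most $2p+8$. The corresponding Wick value vanishes if $k\neq l$ and neither momentum occurs in the history. The other pairs $(k,l)$ number $O(N)$, and their terms are bounded by \eqref{exp}. The induction hypothesis gives $\norm{(Y-\bar y)\Phi}\to0$. By \eqref{K0},
\begin{equation}\label{projection}
\norm{(1-P)\Phi}\leq K_0^{-1}\norm{(Y-\bar y)\Phi}\longrightarrow0,
\end{equation}
uniformly over these histories.

Let $\w$ have times at most $t_{j+1}$. Let $B$ be the product of the moving letters of $\w^{t_j}$, and let $\Phi^\pm$ be the monitored vectors at time $t_j$ of the other letters. Then
$$\lim_{t\downarrow t_j}\Cor_{j+1}(\w^t)=\br{P\Phi^-,BP\Phi^+},\qquad\Cor_j(\w^{t_j})=\br{\Phi^-,B\Phi^+} .$$
Proposition \ref{prop:apriori} bounds $\norm{B\Phi^+}$. It also bounds $\norm{B^*P\Phi^-}$, by applying the letters of $B^*$ at a time $t\downarrow t_j$. From \eqref{projection} and the induction hypothesis we deduce
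\begin{equation}\label{start}
\lim_{t\downarrow t_j}\Cor_{j+1}(\w^t)=\Wick(\w^{t_j})+o(1),
\end{equation}
uniformly over words of a given length.

\emph{Step 2: uniqueness for the hierarchy.} Fix $\mu\geq2$. For $t\in(t_j,t_{j+1}]$ set
$$\Delta_n(t)=\limsup_{L\to\infty}\ \sup_\w|\Cor_{j+1}(\w)-\Wick(\w)| ,$$
where the supremum is over the words of length at most $n$, multiplicity at most $\mu$ and times at most $t$. By \eqref{exp}, $\Delta_n\leq C_\mu^n$. We subtract Lemmas \ref{lem:hierarchy} and \ref{lem:wickhierarchy}, discard the quartets that are not fresh, and integrate in time from \eqref{start}. Since $\sum_{e\ni k}\sigma_e^2\leq C$, the reverse Fatou lemma gives
$$\Delta_n(t)\leq Cn\int_{t_j}^t\Delta_{n+6}(u)\,du .$$
Suppose that all the $\Delta_n$ vanish on $(t_j,t']$, which is trivially true for $t'=t_j$. After $r$ iterations,
$$\Delta_n(t)\leq\frac{(C(t-t'))^r}{r!}\prod_{i=0}^{r-1}(n+6i)\ C_\mu^{n+6r}\leq(2C_\mu)^n\big(12\,C\,C_\mu^6\,(t-t')\big)^r .$$
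Letting $r\to\infty$, we see that all the $\Delta_n$ vanish on a further interval whose length does not depend on $t'$. Finitely many such steps reach $t_{j+1}$. Since $\mu$ was arbitrary, the statement holds for $j+1$.\qed

\subsection{Proof of Theorem \ref{theo:thermo}}

Let $\Phi$ be the monitored vector of the empty history. By unitarity and \eqref{projection},
\begin{equation}\label{unmonitor}
\sup_{t\leq t_*}\norm{e^{-itH}\Psi-\Phi(t)}\leq\norm{\Psi-\Psi_0}+\sum_{j<t_*/\delta}\norm{(1-P)\Phi(t_j)}\longrightarrow0 .
\end{equation}
Let $t$ and the distinct momenta $k_1,\dots,k_\ell$ depend on $L$ in any way. After passing to a subsequence we may assume that $g_{k_i}(t,t)\to\gamma_i$.

Consider the $2\ell$ occupation numbers of these momenta in the two copies. Their joint factorial moments in $\Phi(t)$ are expectations of products of operators $(a_k^*)^ra_k^r$. By Proposition \ref{prop:wick} they converge to the corresponding products of $r!\,\gamma_i^r$. In particular $\gamma_i\geq0$, and $g(t,t)\geq0$ follows by continuity. Products of geometric laws are determined by their moments. Hence the joint law converges to $\mathcal G\otimes\mathcal G$, where $\mathcal G=\bigotimes_i\mathcal G(\gamma_i)$.

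By \eqref{unmonitor} the same is true in the vector $e^{-itH}\Psi$. There the joint law is $\E[\mathcal P\otimes\mathcal P]$, with $\mathcal P=\mathcal P_t^{k_1,\dots,k_\ell}$. For each $\mathbf r\in\{0,1,\dots\}^\ell$ we obtain $\E\mathcal P(\mathbf r)\to\mathcal G(\mathbf r)$ and $\E[\mathcal P(\mathbf r)^2]\to\mathcal G(\mathbf r)^2$. Thus $\mathcal P(\mathbf r)\to\mathcal G(\mathbf r)$ in $L^2(J)$. By dominated convergence,
$$\E\,d_{TV}(\mathcal P,\mathcal G)=\sum_{\mathbf r}\E\big(\mathcal G(\mathbf r)-\mathcal P(\mathbf r)\big)_+\longrightarrow0 .$$
The times and the momenta were arbitrary, so the convergence is uniform.\qed

\section{The weak coupling limit}\label{sec:weak}

Let $\A$ be the space of Fourier transforms $F(v)=\int e^{iy\cdot v}\,d\mathfrak m(y)$ of finite complex measures, normed by the total variation of $\mathfrak m$. It is a Banach algebra of bounded uniformly continuous functions. It is stable under conjugation and contains the constants and the Schwartz functions.

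\begin{prop}\label{prop:markov}
Under the assumptions of Theorem \ref{theo:main} and for small $\lambda$, the system \eqref{hermitian}--\eqref{KB} has a solution $g,\tilde g\in C([0,T/\lambda^2]^2;\A)$, and
$$\sup_{t\leq T/\lambda^2}\norm{g(t,t)-f(\lambda^2t)}_\A\leq C\lambda^2 .$$
\end{prop}

\subsection{A dispersive estimate}

\begin{lemma}\label{lem:dispersive}
For $F_1,F_2,F_3\in\A$,
\begin{equation}\label{dispersive}
\norm{\Sx_x(F_1,F_2,F_3)}_\A\leq C\br x^{-d}\prod_i\norm{F_i}_\A .
\end{equation}
If the $F_i$ are real, then
\begin{equation}\label{golden}
2\operatorname{Re}\int_0^\infty\Sx_x(F_1,F_2,F_3)\,dx=\iint W\delta(\xi\cdot\eta)F_1(v')F_2(v'_*)F_3(v_*)\,d\xi\,d\eta .
\end{equation}
\end{lemma}

\begin{proof}
By superposition it suffices to prove \eqref{dispersive} for $F_i(v)=e^{iy_i\cdot v}$, uniformly in the $y_i$. In that case $2\pi\Sx_x$ is a plane wave in $v$ multiplied by
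$$\iint W\,e^{ix\xi\cdot\eta+iy\cdot\xi+iy'\cdot\eta}\,d\xi\,d\eta,\qquad y=y_1+y_3,\quad y'=y_2+y_3 .$$
As a function of $(v,\xi,\eta)$, $W$ is smooth and compactly supported. So the $\A$-norm of this integral is bounded uniformly in $x,y,y'$. For $x\neq0$, the Fourier transform of $e^{ix\xi\cdot\eta}$ on $\R^{2d}$ has constant modulus $(2\pi/|x|)^d$. Expanding $W$ in plane waves in $(v,\xi,\eta)$ therefore gives the bound $C|x|^{-d}\|\widehat W\|_{L^1}$. This proves \eqref{dispersive}.

For fixed $v$, $2\pi\Sx_x=\int e^{ix\Omega}G(\Omega)\,d\Omega$, where $G(\Omega)$ is the right-hand side of \eqref{golden} with $\delta(\xi\cdot\eta-\Omega)$ in place of $\delta(\xi\cdot\eta)$. The function $G$ is real and compactly supported. It is continuous, as one sees by integrating first over the hyperplane in $\eta$, since $|\xi|^{-1}$ is locally integrable. Fourier inversion at $\Omega=0$ gives \eqref{golden}.
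\end{proof}

\subsection{Proof of Proposition \ref{prop:markov}}

We first check that $f\in C^1([0,T];\A)$. The measure $\delta(\xi\cdot\eta)\,d\xi\,d\eta$ is locally finite. Hence $Q_W$ is a continuous polynomial map on $C_b^m(\R^d)$ for every $m$, and the usual product estimate gives
$$\norm{Q_W(F)}_{C^m}\leq C_m(1+\norm F_{L^\infty})^2\norm F_{C^m}.$$
By the Cauchy-Lipschitz theorem and Gr\"onwall's lemma, the bounded solution $f$ belongs to $C^1([0,T];C_b^m)$ for every $m$. Since $f-f_0$ is supported in $B_0$, the claim follows.

We now build an approximate solution. Put $n(t)=f(\lambda^2t)$ and, with $n=n(t)$,
$$\Gamma(t)=\int_0^\infty\big[\Sx_x(1+n,1+n,n)-\Sx_x(n,n,1+n)\big]dx .$$
For $s\leq t\leq T/\lambda^2$ set
$$g^0(t,s)=e^{-\lambda^2\int_s^t\Gamma}\,n(s),\qquad\tilde g^0(t,s)=e^{-\lambda^2\int_s^t\Gamma}\,(1+n(s)),$$
and extend these functions by \eqref{hermitian}. They are bounded in $\A$ uniformly in $\lambda$, and they are Lipschitz in $(t,s)$ with constant $C\lambda^2$.

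We insert $(g^0,\tilde g^0)$ in \eqref{KB} and measure the errors in $\A$. By \eqref{dispersive} and $d\geq3$, we have $I(t,s)=O(\br{t-s}^{-2})$. In the integrals over $u$, replacing $u$ by $t$ in all the arguments of $g^0$ and $\tilde g^0$ costs at most
$$C\lambda^2\int_0^\infty x\br x^{-d}dx\leq C\lambda^2 .$$
Extending the integral in $x=t-u$ from $[0,r]$ to $[0,\infty)$ costs $O(\br r^{-2})$. For $X\in\{g^0,\tilde g^0\}$ we find
$$I(t,s)-\int_s^t(\tilde\Sigma-\Sigma)(t,u)X(u,s)\,du=-\Gamma(t)X(t,s)+O\big(\lambda^2+\br{t-s}^{-2}\big).$$
On the diagonal, using \eqref{golden},
\begin{align*}
2\operatorname{Re}I(t,t)&=2\operatorname{Re}\int_0^\infty\big[(1+n)\Sx_x(n,n,1+n)-n\,\Sx_x(1+n,1+n,n)\big]dx+O\big(\lambda^2+\br t^{-2}\big)\\
&=Q_W(n(t))+O\big(\lambda^2+\br t^{-2}\big).
\end{align*}

Integrate \eqref{KB} along the diagonal from $(0,0)$ to $(s,s)$, and then from $(s,s)$ to $(t,s)$. This gives a fixed point equation $U=\mathcal TU$ for continuous pairs $U=(g,\tilde g)$ that satisfy \eqref{hermitian}. The two errors above are multiplied by $\lambda^2$ and integrated over intervals of length at most $T/\lambda^2$. Thus, with $U^0=(g^0,\tilde g^0)$,
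$$\sup\norm{\mathcal TU^0-U^0}_\A\leq C_1\lambda^2 .$$
If $U$ and $U'$ are within uniform distance $1$ of $U^0$, \eqref{dispersive} gives, for $s\leq t$,
$$\norm{(\mathcal TU-\mathcal TU')(t,s)}_\A\leq C_2\lambda^2\int_0^t\sup_{[0,u]^2}\norm{U-U'}_\A\,du .$$
The constants $C_1,C_2$ do not depend on $\lambda$. Use the norm $\sup_{s\leq t}e^{-2C_2\lambda^2t}\norm{U(t,s)}_\A$, and assume that $2C_1\lambda^2e^{2C_2T}\leq1$. Then $\mathcal T$ maps the closed ball of centre $U^0$ and radius $2C_1\lambda^2$ into itself and contracts it by a factor $1/2$. Its fixed point is the required solution.\qed

\subsection{Proof of Theorem \ref{theo:main}}

Fix a small $\lambda$ and apply Theorem \ref{theo:thermo} with $t_*=T/\lambda^2$ to the solution of Proposition \ref{prop:markov}. A monotone coupling shows that $d_{TV}(\mathcal G(m),\mathcal G(m'))\leq|m-m'|$. This gives \eqref{main2}.

Let $t=\tau/\lambda^2$. Theorem \ref{theo:thermo} with $\ell=1$ determines the limit of the mean of $\min(n_k,M)$ for every $M$. The laws $\mathcal G(g_k(t,t))$ are uniformly integrable. Hence $\E(g_k(t,t)-\br{n_k}_t)_+\to0$ uniformly in $k$ and $t$, and
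$$\limsup_{L\to\infty}\ \sup_{\tau,k}\ \E\big(f(\tau,k)-\br{n_k}_t\big)_+\leq C\lambda^2 .$$
The quantum dynamics conserves the number of particles and \eqref{BN} conserves mass. So, uniformly in $\tau$ and $J$,
$$\frac1N\sum_{k\in\Lambda}\big(f(\tau,k)-\br{n_k}_t\big)=\frac1N\sum_{k\in\Lambda}\big(f(\tau,k)-f_0(k)\big)\longrightarrow0 .$$
The identity $|x|=2x_+-x$ now gives \eqref{main1}.\qed

\section{Hard spheres up to the blow-up time}\label{sec:hard}

In this section $d=3$ and $f$ is the hard spheres solution on $[0,T]$, with $T<T_0$. We may assume that its mass $M_0$ is positive. Set $\varphi(v)=\br v^{-10}$ and $\norm h=\sup|h|/\varphi$. Let $f^R$ be the maximal solution of \eqref{BN} in $C_b(\R^3)$ with $W=W_R$ and datum $f_0$. As usual, it is non-negative because the loss term contains $f^R(v)$ as a factor.

\begin{prop}\label{prop:cutoff}
For large $R$, the solution $f^R$ exists on $[0,T]$, and $\sup_{[0,T]}\norm{f-f^R}\leq CR^{-2}$.
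\end{prop}

\begin{proof}
Write $d\mathfrak c=\delta(\xi\cdot\eta)\,d\xi\,d\eta$. Integrating against $d\mathfrak c$ means integrating over the plane $\eta\perp\xi$ and then against $d\xi/|\xi|$. We also have $\int F(v_*)\,d\mathfrak c=\pi\int|v-v_*|F(v_*)\,dv_*$. The integral of $\varphi$ over a plane at distance $p$ from the origin is $\frac\pi4\br p^{-8}$, and $\int\varphi(v+\xi)|\xi|^{-1}d\xi\leq C\br v^{-1}$. Finally, one of $|v'|,|v'_*|$ is at least $|v|/\sqrt2$. These facts give
\begin{equation}\label{planes}
\int(\varphi'+\varphi'_*)\varphi_*\,d\mathfrak c\leq C,\qquad\int\varphi'\varphi'_*\,d\mathfrak c\leq C\br v\varphi,\qquad\varphi'\varphi'_*\leq C\varphi\,(\varphi'+\varphi'_*).
\end{equation}

Let $h=f-f^R$, and work on an interval where $\norm h\leq1$. Then
$$\partial_\tau h=Q_{W_R}(f)-Q_{W_R}(f-h)+(Q_1-Q_{W_R})(f).$$
We have $1-W_R\leq R^{-2}(|v|^2+|v_*|^2)=R^{-2}(|v'|^2+|v'_*|^2)$, and $f$ decays faster than every power. By \eqref{planes}, the last term has norm at most $CR^{-2}$. Again by \eqref{planes}, the cubic terms of the first difference have norm at most $C\norm h$. Using the symmetry $\xi\leftrightarrow\eta$, its quadratic terms are
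$$\int W_R\big[2h'f'_*-hf_*-fh_*-h'h'_*+hh_*\big]d\mathfrak c .$$

Set $D(v)=\pi M_0|v|\chi(|v|^2/R^2)$. Note that
$$0\leq\chi(|v|^2/R^2)-W_R\leq C\frac{|v_*|^2}{R^2}\one_{|v|\leq2R}.$$
Hence the term $-hf_*$ contributes $-Dh+O(\varphi\norm h)$. The term $fh_*$ contributes $O(\varphi\norm h)$, by the decay of $f$. The last two terms contribute at most $C(1+D)\varphi\norm h^2$.

It remains to estimate the term $2h'f'_*$. Let $\theta\in(0,1)$. The region where $|v|\leq1$ or $|v'_*|\geq\theta|v|$ contributes at most $C_\theta\varphi\norm h$, by the decay of $f$. In the other region we fix $v'_*$ and integrate over the plane of the points $v'$. Its distance $p$ from the origin satisfies $p^2\geq|v|^2-|v'_*|^2\geq(1-\theta^2)|v|^2$. Therefore
$$2\int_{|v'_*|<\theta|v|}\varphi'f'_*\,d\mathfrak c\leq\frac{\pi M_0}{2(1-\theta)(1-\theta^2)^4}\,\frac{\br v^2}{|v|}\,\varphi .$$
Fix $\theta$ so small that the first factor is at most $\frac34\pi M_0$. Since $W_R\leq\chi(|v|^2/R^2)$, we obtain altogether
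$$|\partial_\tau h+Dh|\leq\varphi\Big[\big(\tfrac34+C\norm h\big)D\norm h+C\norm h+CR^{-2}\Big].$$

Let $y(\tau)=\sup_{[0,\tau]}\norm h$, a continuous function with $y(0)=0$. As long as $y\leq1$ and $Cy\leq1/8$, Duhamel's formula gives
$$y(\tau)\leq\frac78y(\tau)+C\int_0^\tau\big(y(u)+R^{-2}\big)du ,$$
and so $y\leq CR^{-2}$ by Gr\"onwall's lemma. For large $R$ this improves the assumed bounds on $y$. By continuity it holds on the part of $[0,T]$ where $f^R$ exists. In particular $f^R$ stays bounded, so it exists on all of $[0,T]$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theo:hard}]
For each large $R$, apply Theorem \ref{theo:main} to $W_R$ and $f^R$. By Proposition \ref{prop:cutoff}, $|f-f^R|\leq CR^{-2}\varphi$. The sums $L^{-3}\sum_k\varphi(k)$ are bounded for $L\geq1$. Hence replacing $f^R$ by $f$ changes the left-hand sides of \eqref{main1} and \eqref{main2} by $O(R^{-2})$. Let $\lambda\to0$ and then $R\to\infty$.
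\end{proof}

\end{document}
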